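\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\fh{\mathcal H}
\newcommand\fd{\mathcal D}
\newcommand\ce{\mathcal E}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Property $(T)$ and stable ergodicity]{Property $(T)$, ergodic
components, and stable ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary volume preserving $C^1$ actions of discrete Kazhdan
groups on closed manifolds. Every such action has only finitely many
ergodic components of positive volume, and their size and Sobolev
regularity are bounded uniformly in a $C^1$ neighborhood of the action.
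Outside these components the action preserves a measurable field of
non-zero semidefinite quadratic forms.

If no such field exists, the number of ergodic components is unchanged by
$C^1$ perturbation, so ergodicity implies stable ergodicity. The proofs
use no uniform hyperbolicity, no algebraic model, and no H\"older
continuity of derivatives.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Throughout, $M$ is a closed connected manifold of dimension $d\geq1$ with
a smooth probability volume $m$. Our principal result is this.

\begin{theorem}\label{theorem:main}
Let $\G$ be a discrete group with property $(T)$, and let $\rho$ be an
action of $\G$ on $M$ by volume preserving $C^1$ diffeomorphisms.
\begin{enumerate}
\item The action has only finitely many ergodic components of positive
volume.
\item If $\rho$ preserves no semidefinite metric, then these components
cover $M$ up to a null set, and every volume preserving action sufficiently
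$C^1$ close to $\rho$ has the same number of ergodic components. In
particular, if such a $\rho$ is ergodic, then it is stably ergodic.
\end{enumerate}
\end{theorem}

The terms are used in the following sense.

\begin{defn}
An {\em ergodic component of positive volume} is an invariant set $A$ with
$m(A)>0$ on which the action is ergodic. A {\em semidefinite metric} is a
measurable field of positive semidefinite quadratic forms $g_x$ on $T_xM$
which is not zero almost everywhere. An action is {\em stably ergodic} if
all volume preserving $C^1$ actions in some $C^1$ neighborhood of it are
ergodic.
\end{defn}

\noindent{\bf Remark:} The hypothesis of (2) holds if, for almost every
$x$, the Oseledets stable subspaces of the maps $\rho(\g)$, $\g\in\G$,
together span $T_xM$. Indeed, let $g$ be invariant and let $v$ be stable
for $\rho(\g)$. Then $g_x(v)=g_{\g^nx}(D\g^nv)$, and the right side tends
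to zero along the returns of $x$ to a set on which $g$ is bounded. So one
element with no zero Lyapunov exponents is enough.

\medskip
With no hypothesis on metrics we obtain an alternative.

\begin{theorem}\label{theorem:alternative}
Let $\rho$ be an ergodic volume preserving $C^1$ action on $M$ of a discrete
group with property $(T)$. Then every volume preserving action sufficiently
$C^1$ close to $\rho$ is either ergodic or has no ergodic component of
positive volume.
\end{theorem}

The statement one would most like is that every ergodic volume preserving
action of a Kazhdan group is stably ergodic. We fall short of this. If an
ergodic $\rho$ preserves a semidefinite metric, we cannot exclude the second
possibility in Theorem \ref{theorem:alternative}.

Earlier work on these questions assumes that the action is isometric,
algebraic, or uniformly hyperbolic in some sense. Fisher and Margulis
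\cite{FM1} proved that isometric actions of Kazhdan groups are locally
rigid under $C^k$ perturbation, $k>1$, and in \cite{FM2} they did the same
for affine actions of higher rank lattices in higher regularity. For these
actions ergodicity persists because the action itself does. Schmidt
\cite{Sc} proved that volume preserving weakly hyperbolic $C^2$ actions are
ergodic. DeWitt and Dolgopyat \cite{DD} obtained an essential spectral gap
for random diffeomorphisms that expand all covectors on average, uniformly,
and with Zhang \cite{DDZ} they proved ergodicity of such systems. For a
general volume preserving action of a Kazhdan group, Seydoux \cite{Se} and
Katok, Lewis and Zimmer \cite{KLZ} showed that $C^1$ perturbations preserve
an absolutely continuous probability measure. When $\rho$ is ergodic and
preserves no semidefinite metric, Theorem \ref{theorem:dimension} below
shows that this measure is unique.

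Two examples indicate the scope of Theorem \ref{theorem:main}. By gluing
blown up tori as in \cite{KL}, one obtains actions of finite index
subgroups of $SL(n,\mathbb Z)$, $n\geq3$, on connected manifolds with
several ergodic components. They satisfy the hypothesis of (2), but none of
the uniform hypotheses above, since those imply ergodicity. Without
property $(T)$, part (1) fails even for one $C^\infty$ diffeomorphism with
no zero exponents \cite{DHP}.

We now outline the proof. Let $f$ be an invariant function and smooth it
with the heat kernel. A commutator estimate shows that the part of $f$ in a
wide band of frequencies is almost invariant, so by property $(T)$ it is
near an invariant function. We let the band move to infinity and take an
ultralimit. Invariant vectors in the limit have spectral measures on
$T^*M$, and these are invariant under the derivative. Such a measure
determines an invariant notion of length for covectors. Over volume, this
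is a semidefinite metric.

The measure may, however, lie over a singular measure on $M$, about which
our hypotheses say nothing. Two arguments deal with this. For part (1) we
use the invariant length to cut off frequencies invariantly. An invariant
function is constant on an ergodic component, and a function with bounded
frequencies cannot be constant on a set of definite density unless it is
constant nearby. This forces the energy of the indicator function of a
component to decay geometrically with the scale. For part (2) we take a new
invariant vector of the lowest possible frequency. If it concentrates over
a singular measure, then its absolute value yields one of lower frequency.

\medskip
\noindent{\bf Plan of the paper:} Section \ref{section:defs} states three
more precise theorems and derives the results above from them. Section
\ref{section:limits} constructs the limit action, and Section
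\ref{section:invariant} studies its invariant vectors. The three theorems
are proved in Sections \ref{section:regularity} and \ref{section:stability}.
The appendix records the sources of the ideas we use.

\section{\bf Definitions and statements of main results}\label{section:defs}

\subsection{\bf Property $(T)$ and the heat semigroup}
Fix a discrete group $\G$ with property $(T)$ and a finite symmetric
generating set $S$. We use property $(T)$ in the following form
\cite[Section 1.1]{BHV}. There is a constant $D$ such that, for every
unitary representation $\pi$ of $\G$ and every vector $h$,
\begin{equation}\label{equation:T}
\|h-Eh\|\leq D\max_{s\in S}\|\pi(s)h-h\|,
\end{equation}
where $E$ is the orthogonal projection onto the invariant vectors.

We write $\rho_n\to\rho$ if $\rho_n(s)\to\rho(s)$ in $\Diff^1(M)$ for all
$s\in S$. Any $C^1$ action $\rho$ defines a unitary representation on
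$L^2(M)=L^2(M,m)$ by
$$\pi_\rho(\g)h=J_\g^{1/2}\cdot h\circ\rho(\g)^{-1},\qquad
J_\g=d(\rho(\g)_*m)/dm.$$
Let $I(\rho)$ be its space of invariant vectors and $E_\rho$ the projection
onto $I(\rho)$. If $\rho_n\to\rho$, then $\pi_{\rho_n}(\g)\to\pi_\rho(\g)$
strongly. Hence, by \eqref{equation:T},
\begin{equation}\label{equation:persist}
E_{\rho_n}z\to z\quad\text{for every }z\in I(\rho).
\end{equation}

Choose a smooth Riemannian metric with volume $m$. Let $\Delta\leq0$ be
its Laplacian, and put $Q_t=e^{t\Delta}$. The parabolic Harnack inequality
of Li and Yau \cite{LY} gives a constant $C$ such that
\begin{equation}\label{equation:harnack}
Q_tw\leq C\tau^dQ_{\tau t}w\qquad(w\geq0,\ \tau\geq1,\ 0<\tau t\leq1).
\end{equation}
For $f\in L^2(M)$ let $\sigma_f$ be the spectral measure of $f$ for
$-\Delta$. We measure the energy of $f$ near the scale $\sqrt t$ by
$$e_f(t)=\int\frac{t\lambda}{(1+t\lambda)^2}\,d\sigma_f(\lambda).$$
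Integration in $t$ gives
\begin{equation}\label{equation:total}
\int_0^te_f(t')\frac{dt'}{t'}=\int\frac{t\lambda}{1+t\lambda}\,d\sigma_f
\leq\int(1-e^{-2t\lambda})\,d\sigma_f=\|f\|^2-\|Q_tf\|^2.
\end{equation}

\noindent{\bf On Constants:} Dependence on $\G$, $S$, $M$ and the metric is
not indicated. The symbols $C$ and $C_T$ may change value from line to
line.

\subsection{\bf The three theorems}
The first is a reverse Sobolev inequality. It has no dynamical hypothesis.

\begin{theorem}\label{theorem:regularity}
Let $\rho$ be a volume preserving $C^1$ action of $\G$ on $M$. There are
$\alpha,C,c>0$ and a $C^1$ neighborhood $U$ of $\rho$ with the following
property. If $\rho'\in U$ preserves volume and $A$ is an ergodic component
of $\rho'$ of positive volume, then
$$\|1_A-m(A)\|_{H^\alpha}\leq C\|1_A-m(A)\|_{L^2},$$
and either $m(A)=1$ or $c\leq m(A)\leq1-c$.
\end{theorem}

\begin{theorem}\label{theorem:continuum}
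Let $\rho$ be a volume preserving $C^1$ action of $\G$ on $M$. Let $Z$ be
an invariant set with $m(Z)>0$ which contains no ergodic component of
positive volume. Then $\rho$ preserves a semidefinite metric that is
non-zero almost everywhere on $Z$.
\end{theorem}

In the third theorem the perturbation need not preserve volume.

\begin{theorem}\label{theorem:dimension}
Let $\rho$ be a volume preserving $C^1$ action of $\G$ on $M$ which
preserves no semidefinite metric. Then $\dim I(\rho')=\dim I(\rho)<\infty$
for every $C^1$ action $\rho'$ sufficiently close to $\rho$.
\end{theorem}

If $w\,m$ is an invariant probability measure for $\rho'$, then
$\sqrt w\in I(\rho')$. Conversely, a unit vector $h\in I(\rho')$ gives the
invariant measure $|h|^2m$. So $\dim I(\rho')=1$ implies that $\rho'$ has
exactly one absolutely continuous invariant probability measure.

\begin{proof}[Proof of Theorem \ref{theorem:main} from Theorems
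\ref{theorem:regularity}--\ref{theorem:dimension}]
There are at most $\max(1,1/c)$ components of positive volume, by Theorem
\ref{theorem:regularity}. Under the hypothesis of (2) their complement is
null, by Theorem \ref{theorem:continuum}. For a volume preserving $\rho'$,
the space $I(\rho')$ consists of the invariant functions. It has finite
dimension $k$ exactly when $M$ is the union of $k$ ergodic components of
positive volume. Theorem \ref{theorem:dimension} now gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:alternative} from Theorem
\ref{theorem:regularity}]
Otherwise there are volume preserving $\rho_n\to\rho$ with ergodic
components $A_n$ such that $0<m(A_n)<1$. For large $n$ we have
$c\leq m(A_n)\leq1-c$, and $1_{A_n}$ is bounded in $H^\alpha$. A
subsequence converges in $L^2$ to the indicator function of a $\rho$
invariant set with volume in $[c,1-c]$. This contradicts ergodicity.
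\end{proof}

\subsection{\bf Smoothing an invariant function}
The next estimate is used for both Theorem \ref{theorem:regularity} and
Theorem \ref{theorem:continuum}. Its point is that the error involves only
the energy near one scale.

\begin{lemma}\label{lemma:commutator}
Let $\rho$ preserve volume, and suppose that each $\rho(s)$, $s\in S$, is
$L$-Lipschitz. Put $C_0=2D(1+L)$. Then for $f\in I(\rho)$ and $t>0$,
$$\|Q_tf-E_\rho Q_tf\|\leq C_0\,e_f(t)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $V=\pi_\rho(s)$. For $k$ of mean zero put
$\|k\|_{-1}=\|(-\Delta)^{-1/2}k\|$. We have
$\|\nabla V^{\pm1}w\|\leq L\|\nabla w\|$. Since $V$ is unitary, duality
gives $\|Vk\|_{-1}\leq L\|k\|_{-1}$. Write $f=w+k$ with
$w=(1-t\Delta)^{-1}f$. Then $k$ has mean zero and
$$t\|\nabla w\|^2=t^{-1}\|k\|_{-1}^2=e_f(t).$$
The spectral theorem gives $\|(Q_t-1)w'\|\leq t^{1/2}\|\nabla w'\|$ for all
$w'\in H^1$, and $\|Q_tk'\|\leq t^{-1/2}\|k'\|_{-1}$ for all $k'$ of mean
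zero. As $Vf=f$,
$$\|VQ_tf-Q_tf\|=\|[V,Q_t-1]w+[V,Q_t]k\|\leq2(1+L)e_f(t)^{1/2}.$$
Now apply \eqref{equation:T}.
\end{proof}

\section{\bf Limits of sequences of actions at a small scale}
\label{section:limits}

Fix $C^1$ actions $\rho_n\to\rho$, positive numbers $r_n\to0$, and a
non-principal ultrafilter $\omega$. Let $\fh$ be the ultrapower of
$L^2(M)$. Its elements are bounded sequences $h=(h_n)$, modulo those of
norm zero, where $\|h\|=\lim_\omega\|h_n\|$. The representations
$\pi_{\rho_n}$ define a unitary representation $\pi$ on $\fh$. By
\eqref{equation:T}, the projection onto its invariant vectors is
$E=(E_{\rho_n})$. In particular, every invariant vector has a
representative with $h_n\in I(\rho_n)$.

\subsection{\bf Spectral measures on the cotangent bundle}
For a continuous vector field $X$ let $p_X(x,\xi)=\xi(X(x))$. Using local
orthonormal frames and a partition of unity, fix smooth vector fields
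$X_1,\dots,X_N$ with $\sum_jp_{X_j}^2=|\xi|^2$. Then
$Y=\sum_j\langle Y,X_j\rangle X_j$ for every vector field $Y$.

We need the following standard facts \cite[Chapters 4, 5 and 14]{Zw}.
Symbols $a\in C_c^\infty(T^*M)$ have quantizations $\Op_r(a)$, which are
smoothing operators. As $r\to0$, in the operator norm on $L^2(M)$:
\begin{enumerate}
\item[(a)] $\limsup\|\Op_r(a)\|\leq\sup|a|$. Moreover
$\Op_r(a)\Op_r(b)=\Op_r(ab)+O(r)$ and $\Op_r(a)^*=\Op_r(\bar a)+O(r)$.
\item[(b)] For a smooth function $\chi$ and smooth vector fields $Y_j$,
$$\chi\,(-irY_1)\cdots(-irY_l)\Op_r(a)=\Op_r(\chi\,p_{Y_1}\cdots p_{Y_l}a)+O(r).$$
\item[(c)] For a Schwartz function $\varphi$, the operator
$\varphi(-r^2\Delta)$ is a semiclassical pseudodifferential operator of
order $-\infty$ with principal symbol $\varphi(|\xi|^2)$. It obeys the same
rules, and its commutator with $\chi$ is $O(r)$.
\end{enumerate}

By (a), $\Op(a)=(\Op_{r_n}(a))$ extends to a $*$-representation of
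$C_0(T^*M)$ on $\fh$. Let $\fh_c$ be the closed span of the ranges of these
operators. They all vanish on $\fh_c^\perp$. On $\fh_c$ the representation
is given by a projection valued measure $P$ on $T^*M$, and we write
$\Op(b)=\int b\,dP$ for Borel functions $b$. For $h\in\fh_c$ put
$W_h(B)=\|P(B)h\|^2$, and let $\overline W_h$ be the projection of $W_h$ to
$M$. If $K\subset M$, then $P(K)$ means $P(T^*M|_K)$. By (b),
multiplication by $\chi\in C(M)$ acts on $\fh_c$ as $\Op(\chi)$. Therefore
\begin{equation}\label{equation:base}
\int\chi\,d\overline W_h=\lim_\omega\int\chi|h_n|^2\,dm.
\end{equation}
By (c), we have $(Q_{\tau r_n^2})=\Op(e^{-\tau|\xi|^2})$ for $\tau>0$.

Let $\fd$ be the dense subspace of those $h\in\fh_c$ for which $W_h$ has
compact support. Such an $h$ has a representative $(\Op_{r_n}(a)h_n)$ with
$a=1$ on $\supp W_h$. We call this a {\em tame} representative. By (b), its
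derivatives $(-ir_nY_1)\cdots(-ir_nY_l)$ are bounded in $L^2$ and represent
$\Op(p_{Y_1}\cdots p_{Y_l})h$. In the other direction,
\begin{equation}\label{equation:criterion}
\text{if $\|h_n\|+r_n\|\nabla h_n\|$ is bounded, then $(h_n)\in\fh_c$.}
\end{equation}
Indeed, let $0\leq\varphi\leq1$ be smooth, compactly supported and equal to
$1$ on $[0,R^2]$. Then
$\|h_n-\varphi(-r_n^2\Delta)h_n\|\leq r_n\|\nabla h_n\|/R$, and we apply
(c).

\subsection{\bf Equivariance}
We let $\G$ act on $T^*M$ through the derivative of the limit action
$\rho$. The following form of Egorov's theorem requires only $C^1$
convergence.

\begin{proposition}\label{proposition:egorov}
The subspace $\fh_c$ is $\pi$ invariant, and
$$\pi(\g)P(B)\pi(\g)^{-1}=P(\g B)$$
for every $\g\in\G$ and every Borel set $B\subset T^*M$.
\end{proposition}

\begin{proof}
Put $\phi_n=\rho_n(\g)^{-1}$, $\phi=\rho(\g)^{-1}$ and
$Vh=(h_n\circ\phi_n)$. The Jacobians converge uniformly, so
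$\pi(\g)=J^{1/2}V$ for a continuous function $J$. By
\eqref{equation:criterion}, $V$ maps $\fd$ into $\fh_c$. Hence $\fh_c$ is
invariant.

Let $\mathcal A$ be the set of bounded Borel functions $b$ on $T^*M$ with
$\pi(\g)\Op(b)\pi(\g)^{-1}=\Op(b\circ\g^{-1})$ on $\fh_c$. It is an
algebra, it is closed under bounded pointwise limits, and it contains
$C(M)$.

Let $X$ be a smooth vector field. Then $Y_n=(\phi_n)_*X$ converges
uniformly to $Y=\phi_*X$, and $p_Y\circ\g^{-1}=p_X$. Take $h,g\in\fd$ with
tame representatives. Expanding $Y_n$ in the fields $X_j$ shows that
$(-ir_nY_nh_n)=\Op(p_Y)h$. Since $X(h_n\circ\phi_n)=(Y_nh_n)\circ\phi_n$,
integration by parts gives
$$\langle Vh,\Op(p_X)g\rangle=\langle V\Op(p_Y)h,g\rangle.$$
Multiplication by $J^{1/2}$ preserves $\fd$ and commutes with $\Op(p_X)$.
So the same identity holds with $\pi(\g)$ in place of $V$. The space $\fd$
is a core for the self-adjoint operators $\Op(p_X)$ and $\Op(p_Y)$. It
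follows that $\pi(\g)\Op(p_Y)\pi(\g)^{-1}=\Op(p_X)$, and so
$\arctan p_Y\in\mathcal A$. These functions and $C(M)$ generate the Borel
sets of $T^*M$. The monotone class theorem finishes the proof.
\end{proof}

It follows that $E$ preserves $\fh_c$, and that it commutes with $P(B)$
when $B$ is invariant. If $h\in\fh_c$ is invariant, then $W_h$ is a finite
invariant measure. In that case $P(B)h$ is invariant whenever $B$ is
invariant up to a $W_h$ null set.

\medskip
\noindent{\bf Remark:} All the errors above are estimated in operator norm.
So this section applies without change to $\bigoplus_{j\geq0}L^2(M)$, with
$\G$ acting diagonally and with a scale $r_{n,j}$ on the $j$th summand,
provided that $\sup_jr_{n,j}\to0$. We use this only for Theorem
\ref{theorem:continuum}.

\section{\bf Invariant vectors for the limit action}\label{section:invariant}

\subsection{\bf An invariant length for covectors}

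\begin{lemma}\label{lemma:gauge}
Let $W=\int W_x\,d\overline W(x)$ be a finite invariant measure on $T^*M$.
There are measurable functions $q$ on $T^*M$ and $\beta:M\to(0,1]$ such
that, $W$ almost everywhere, $q$ is invariant and
$$\beta(x)|\xi|\leq q(x,\xi)\leq|\xi|/\beta(x).$$
If $\overline W\ll m$ and $W$ is not carried by the zero section, then
$\rho$ preserves a semidefinite metric which is non-zero on a set of
positive $\overline W$ measure.
\end{lemma}

\begin{proof}
Let $V_x\subset T_x^*M$ be the span of $\supp W_x$. Draw independent
covectors $\xi_1,\xi_2,\dots$ with law $W_x$ until they span $V_x$, which
happens almost surely. The convex hull of the $\pm\xi_i$ is the unit ball
of a random norm on $V_x$. For $\xi\in V_x$ let $q(x,\xi)$ be the least
median of the norm of $\xi$. Since $W_{\g x}=\g_*W_x$, the function $q$ is
invariant. Choose $\beta(x)$ so that, with probability at least $3/4$, the
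random norm lies between $\beta(x)|\cdot|$ and $|\cdot|/\beta(x)$. Then so
does $q(x,\cdot)$, on all of $V_x$.

The set $\{\xi\in V_x:q(x,\xi)\leq1\}$ is a bounded neighborhood of $0$ in
$V_x$. Let $g_x(v)$ be the mean of $\xi(v)^2$ over this set for Lebesgue
measure on $V_x$. Then $g$ is invariant, and $g_x\neq0$ if $V_x\neq0$. When
$\overline W\ll m$, extend $g$ by zero where the density of $\overline W$
vanishes.
\end{proof}

\subsection{\bf Unique continuation from an ergodic component}

\begin{proposition}\label{proposition:continuation}
Suppose that each $\rho_n$ preserves volume and has an ergodic component
$A_n$ of positive volume. Let $k\in\fh_c$ be invariant, and let $b$ be a
bounded Borel function on $T^*M$ which vanishes on the zero section. Write
$\Op(b)k=(g_n)$. Then for every $\tau\geq0$,
$$\lim_\omega\int\big(Q_{\tau r_n^2}1_{A_n}\big)\,|g_n|^2\,dm=0.$$
\end{proposition}

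We write $\mathbf 1_A$ for the operator on $\fh$ of multiplication by
$(1_{A_n})$. The first step is a limiting form of the fact that a gradient
vanishes almost everywhere on a level set.

\begin{lemma}\label{lemma:level}
Let $h=(h_n)\in\fh_c$, and suppose that
$\lim_\omega\|1_{A_n}(h_n-c_n)\|=0$ for some constants $c_n$. Let
$K\subset M$ be a Borel set such that $h'=P(K)h$ lies in $\fd$. Then
$\mathbf 1_A\Op(p_X)h'=0$ for every smooth vector field $X$.
\end{lemma}

\begin{proof}
Let $w$ be a smooth real function, $c$ a real constant, $0\leq\chi\leq1$ a
smooth function, and $\varepsilon>0$. Put $p=rXw$ and
$$F=p\cdot\max\big(-\varepsilon|p|,\ \min(w-c,\varepsilon|p|)\big).$$
This function is Lipschitz, and $|F|\leq\varepsilon p^2$. On
$\Omega=\{|w-c|<\varepsilon|p|\}$ we have $rXF=p^2+(w-c)\,rXp$. Off
$\Omega$ we have $F=\pm\varepsilon p|p|$. Thus almost everywhere
$$|rXF-1_\Omega\,p^2|\leq2\varepsilon|p|\,|rXp|.$$
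Integration by parts gives
$|\int\chi^2\,rXF\,dm|\leq C\varepsilon r\|p\|^2$, where $C$ depends on
$\chi$ and $X$. Off $\Omega$ we have $p^2\leq\varepsilon^{-2}(w-c)^2$. So
for any measurable set $A$,
$$\int_A\chi^2p^2\leq\varepsilon^{-2}\int_A\chi^2(w-c)^2
+2\varepsilon\|p\|\,\|rXp\|+C\varepsilon r\|p\|^2.$$

Apply this to the real and imaginary parts of a tame representative of
$h'$, with the corresponding parts of $c_n$. In the limit we get
$$\|\mathbf 1_A\chi\Op(p_X)h'\|^2\leq\varepsilon^{-2}\|\chi(h'-h)\|^2
+4\varepsilon\|\Op(p_X)h'\|\,\|\Op(p_X^2)h'\|.$$
Let $\chi\to1_K$ in $L^2(\overline W_h)$. Then $\chi(h'-h)\to0$ and
$\chi\Op(p_X)h'\to\Op(p_X)h'$. Finally let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:continuation}]
We begin with $\tau=0$. Take $q$ and $\beta$ from Lemma \ref{lemma:gauge}
for the measure $W_k$, and fix $R>0$. The vector $h=P(\{q\leq R\})k$ is
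invariant. So it has a representative with $h_n\in I(\rho_n)$, and $h_n$ is
constant on $A_n$ by ergodicity. Let $K=\{\beta\geq1/R\}$ and $k_R=P(K)h$.
The measure $W_{k_R}$ is carried by $\{|\xi|\leq R^2\}$, so $k_R\in\fd$.
Lemma \ref{lemma:level} gives $\mathbf 1_A\Op(p_X)k_R=0$. Applying the
lemma repeatedly, now with $K=M$ and $c_n=0$, we get
$$\mathbf 1_A\Op(p_{Y_1}\cdots p_{Y_l})k_R=0$$
for all $l\geq1$ and all smooth vector fields $Y_j$. By the
Stone--Weierstrass theorem these products span a dense subspace of
$C_0(\{0<|\xi|\leq R^2\})$. Hence $\mathbf 1_A\Op(b)k_R=0$ for all $b$ as
in the statement. As $R\to\infty$ we have $k_R\to k$, and so
$\mathbf 1_A\Op(b)k=0$.

Now let $\tau$ be arbitrary. Let $\mathcal N\subset\fd$ be the space of
vectors $\Op(b)k$ with $b$ bounded and vanishing outside
$\{0<|\xi|\leq R\}$. Since $R$ is arbitrary, it is enough to treat
$g\in\mathcal N$. Put $u_{n,\tau}=Q_{\tau r_n^2}1_{A_n}$, which takes
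values in $[0,1]$, and define
$$\Phi_g(\tau)=\lim_\omega\int u_{n,\tau}|g_n|^2\,dm,\qquad
\theta(\tau)=\sup\{\Phi_g(\tau):g\in\mathcal N,\ \|g\|\leq1\}.$$
We have just shown that $\theta(0)=0$. For a tame representative of $g$,
$$\frac d{d\tau}\int u_{n,\tau}|g_n|^2
=2\,\mathrm{Re}\int u_{n,\tau}\,\bar g_n\,r_n^2\Delta g_n
+2\sum_j\int u_{n,\tau}|r_nX_jg_n|^2.$$
The second derivative is $\int u_{n,\tau}(r_n^2\Delta)^2|g_n|^2$, which is
bounded uniformly in $n$ and $\tau$. So the formula for the first
derivative passes to the limit. The sequences $(r_n^2\Delta g_n)$ and
$(r_nX_jg_n)$ represent $-\Op(|\xi|^2)g$ and $i\Op(p_{X_j})g$, which lie in
$\mathcal N$. By the Cauchy--Schwarz inequality,
$|\Phi_g'(\tau)|\leq4R^2\theta(\tau)\|g\|^2$. Thus
$\theta(\tau)\leq4R^2\int_0^\tau\theta$, and Gronwall's inequality gives
$\theta=0$.
\end{proof}

\section{\bf Proof of Theorem \ref{theorem:regularity}}
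\label{section:regularity}

Fix a neighborhood $U_0$ of $\rho$ and a constant $L$ such that the
generators are $L$-Lipschitz for all actions in $U_0$. Let $C_0$ be the
constant of Lemma \ref{lemma:commutator}, and put $C_1=6C_0^2+7$. Given a
set $A$, we write
$$f=1_A,\qquad u_t=Q_tf,\qquad e=e_f,\qquad
G(t)=\int_{\{u_t\geq1/8\}}|\nabla u_t|^2\,dm.$$
Thus $G$ is the energy in the region where $A$ has definite density. We
bound its integral over a window of scales by the energy at the two ends.
It is essential that $C_1$ does not depend on the length of the window.

\begin{proposition}\label{proposition:window}
For every $T>1$ there are $t_0>0$ and a neighborhood $U\subset U_0$ of
$\rho$ with the following property. If $\rho'\in U$ preserves volume, $A$
is an ergodic component of $\rho'$ of positive volume, and $0<t\leq t_0$,
then
$$\int_t^{Tt}G(s)\,ds\leq C_1\big(e(t)+e(Tt)\big).$$
\end{proposition}

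\begin{proof}
Suppose that the inequality fails for $\rho_n\to\rho$, components $A_n$,
and times $t_n\to0$. We add a subscript $n$ to the objects attached to
$A_n$. Put $r_n=t_n^{1/2}$ and $N_n^2=e_n(t_n)+e_n(Tt_n)$. This number is
positive, since otherwise $f_n$ is constant and the inequality holds. Let
$$h_n=N_n^{-1}(Q_{t_n}-Q_{Tt_n})f_n,\qquad k_n=E_{\rho_n}h_n.$$
For $a\geq0$ we have
\begin{equation}\label{equation:band}
(1+a)(e^{-a}-e^{-Ta})^2\leq C_T\,\frac a{(1+a)^2}.
\end{equation}
So $h=(h_n)$ lies in $\fh_c$, by \eqref{equation:criterion}. Hence
$k=(k_n)=Eh$ is an invariant vector in $\fh_c$.

Define a seminorm on $L^2(M)$ by
$$[w]_n^2=\int_{t_n}^{Tt_n}\int_{\{Q_sf_n\geq1/8\}}|\nabla Q_sw|^2\,dm\,ds.$$
Our assumption is that $[f_n/N_n]_n^2>C_1$. We estimate the three terms in
$$f_n/N_n=k_n+(h_n-k_n)+(f_n/N_n-h_n).$$

For the first term, \eqref{equation:harnack} gives $Q_{Tt_n}f_n\geq1/C_T$
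on the region of integration when $n$ is large. Therefore
$$[k_n]_n^2\leq C_T\int_1^T\sum_j\int(Q_{Tt_n}f_n)\,
|r_nX_jQ_{\tau t_n}k_n|^2\,dm\,d\tau.$$
The sequence $(r_nX_jQ_{\tau t_n}k_n)$ represents
$i\Op(p_{X_j}e^{-\tau|\xi|^2})k$. By Proposition
\ref{proposition:continuation}, the integral over $M$ tends to zero along
$\omega$ for each $\tau$. It is Lipschitz in $\tau\in[1,T]$, uniformly in
$n$. Hence $\lim_\omega[k_n]_n=0$.

For the second term, we have
$[w]_n^2\leq\int_0^\infty\|\nabla Q_sw\|^2ds\leq\frac12\|w\|^2$ for any
$w$. Lemma \ref{lemma:commutator} gives $\|h_n-k_n\|\leq2C_0$. So
$[h_n-k_n]_n^2\leq2C_0^2$.

For the third term, put $a=t_n\lambda$ and $b=Tt_n\lambda$. Integrating
over all of $M$ gives
\begin{align*}
N_n^2\,[f_n/N_n-h_n]_n^2
&\leq\int\tfrac12(e^{-2a}-e^{-2b})(1-e^{-a}+e^{-b})^2\,d\sigma_{f_n}\\
&\leq\int\big(e^{-2a}(1-e^{-a})^2+e^{-2b}(1-e^{-2b})\big)\,d\sigma_{f_n}\\
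&\leq e_n(t_n)+2e_n(Tt_n)\leq2N_n^2.
\end{align*}
Altogether $\lim_\omega[f_n/N_n]_n^2\leq3(2C_0^2+2)<C_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:regularity}]
Apply Proposition \ref{proposition:window} with $\log T=16C_1$. Put
$$\ce(t)=\|f\|^2-\|u_t\|^2=2\int_0^t\|\nabla u_s\|^2\,ds=\int u_t(1-u_t)\,dm.$$
This is non-decreasing in $t$, and it is at most $v=m(A)(1-m(A))$.

Let $t\leq t_0$. Integrate the inequality of the proposition, at time $t'$,
against $dt'/t'$ over $(0,t]$. By Fubini's theorem and
\eqref{equation:total},
$$\log T\int_0^tG(s)\,ds\leq2C_1\ce(Tt),\qquad\text{so}\qquad
\int_0^tG(s)\,ds\leq\tfrac18\ce(Tt).$$

Next we bound the energy in the region where $A$ has low density. Choose
$\psi\in C^2[0,1]$ with $\psi(0)=\psi(1)=0$ and $0\leq-\psi''\leq1$, such
that $-\psi''=1$ on $[0,1/8]$ and $\psi''=0$ on $[1/4,1]$. The Green
function of $[0,1]$ with pole $y$ is at most $y(1-y)$. Hence
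$\psi(y)\leq\frac14y(1-y)$. Since $\psi(f)=0$ and
$\frac d{ds}\int\psi(u_s)=-\int\psi''(u_s)|\nabla u_s|^2$, we get
$$\int_0^t\int_{\{u_s<1/8\}}|\nabla u_s|^2\,dm\,ds\leq\int\psi(u_t)\,dm
\leq\tfrac14\ce(t).$$
Adding the two estimates gives
$\frac12\ce(t)\leq\frac14\ce(t)+\frac18\ce(Tt)$. That is,
$$\ce(t)\leq\tfrac12\ce(Tt)\qquad(t\leq t_0).$$
By iteration, $\ce(t)\leq Ct^{\alpha_0}v$ for all $t>0$, where
$\alpha_0=\log2/\log T$. As $\sigma_f([1/t,\infty))\leq2\ce(t)$, we obtain
$\int\lambda^\alpha d\sigma_f\leq Cv$ for $\alpha=\alpha_0/2$. Since
$v=\|1_A-m(A)\|^2$, this is the Sobolev estimate.

Finally let $g=1_A-m(A)$, so that $\|g\|_{L^1}=2v$. Choose $t_1$,
independent of $\rho'$ and $A$, with $\ce(t_1)\leq v/2$. The heat kernel at
time $t_1$ is bounded, so
$$v/2\leq v-\ce(t_1)=\|Q_{t_1}g\|^2\leq C\|g\|_{L^1}^2=4Cv^2.$$
Thus either $v=0$ or $v\geq1/(8C)$.
\end{proof}

\section{\bf Semidefinite metrics and stability}\label{section:stability}

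\subsection{\bf Proof of Theorem \ref{theorem:continuum}}
By exhaustion, it suffices to find an invariant semidefinite metric which
is non-zero on a subset of $Z$ of positive volume. The invariant
$\sigma$-algebra has no atoms in $Z$. So there is an orthogonal sequence of
invariant functions $f_n$ with $|f_n|=1_Z$. It tends weakly to zero, and
hence there are $s_n\to0$ with $\sigma_{f_n}([0,1/s_n])\to0$.

Fix $T\geq4$ with $\log T>52C_0^2$, where $C_0$ is as in Lemma
\ref{lemma:commutator}. Averaging over $[s_n,Ts_n]$ against $dt/t$ and
using \eqref{equation:total}, we find $t_n$ in this interval such that
$$\sum_{j\geq0}e_{f_n}(t_{n,j})\leq\frac{m(Z)}{\log T},\qquad
\text{where }t_{n,j}=T^{-j}t_n.$$
We apply the remark at the end of Section \ref{section:limits}, with
$\rho_n=\rho$ and $r_{n,j}^2=t_{n,j+1}$. Let $h$ be the vector with
components
$$h_{n,j}=(Q_{t_{n,j+1}}-Q_{t_{n,j}})f_n.$$
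It lies in $\fh_c$, by \eqref{equation:band} and
\eqref{equation:criterion}. The spectral multiplier defining $h_{n,j}$ is
$d_j=e^{-a_{j+1}}-e^{-a_j}\geq0$, where $a_j=t_{n,j}\lambda$. Note that
$\sum_jd_j\leq1$. We check three things about $Eh$.

First, $Eh\neq0$. If $a_0\geq1$, choose $j$ with $a_{j+1}<1\leq a_j$. Then
$d_j+d_{j+1}\geq e^{-1/4}-e^{-1}$, and so $\sum_jd_j^2\geq1/13$. Therefore
$\|h\|^2\geq m(Z)/13$. On the other hand, Lemma \ref{lemma:commutator}
gives $\|h-Eh\|^2\leq4C_0^2m(Z)/\log T<m(Z)/13$.

Second, $W_{Eh}$ gives no mass to the zero section $O$. Since
$d_j\leq Ta_{j+1}$ and the $a_j$ form a geometric sequence,
$\sum_je^{-2\tau a_{j+1}}d_j^2\leq C_T\tau^{-2}$. So
$\Op(e^{-\tau|\xi|^2})h\to0$ as $\tau\to\infty$, which means that
$P(O)h=0$. As $O$ is invariant, $P(O)Eh=0$ also.

Third, $\overline W_{Eh}\ll m|_Z$. For smooth $\chi$ we have
$\|[\chi,Q_t]\|=O(t^{1/2})$, and $\sum_jt_{n,j}\to0$. Together with
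$\sum_jd_j^2\leq1$, this gives
$\|\chi h\|\leq\lim_\omega\|\chi f_n\|=\|\chi1_Z\|$. So
$\overline W_h\leq m|_Z$. Any set which is null for $m|_Z$ is contained in
an invariant Borel set $N$ which is null for $m|_Z$. Then
$P(N)Eh=EP(N)h=0$.

Lemma \ref{lemma:gauge}, applied to $W_{Eh}$, gives the required metric.
\qed

\subsection{\bf Proof of Theorem \ref{theorem:dimension}}
By Theorems \ref{theorem:regularity} and \ref{theorem:continuum}, the space
$I=I(\rho)$ has finite dimension. By \eqref{equation:persist},
$\dim I(\rho')\geq\dim I$ for $\rho'$ near $\rho$. If the theorem fails,
there are therefore $\rho_n\to\rho$ such that
$I_n=I(\rho_n)\cap I^\perp$ is non-zero.

{\em Choice of the scale.} Let $\kappa_n(t)$ be the norm of the restriction
of $Q_t$ to $I_n$. It is continuous and non-increasing for $t>0$, and it
tends to $1$ as $t\to0$. Any weak limit of a bounded sequence $h_n\in I_n$
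is $\pi_\rho$ invariant and orthogonal to $I$, so it is zero. Since $Q_t$
is compact, $\kappa_n(t)\to0$ for each fixed $t$. So for large $n$ there is
$t_n$ with $\kappa_n(t_n)=1/2$, and $t_n\to0$. We form the limit of Section
\ref{section:limits} with $r_n=t_n^{1/2}$.

Regard $I$ as a space of constant sequences. Its vectors are invariant and
are fixed by $\Op(e^{-|\xi|^2})$. So they lie in $P(O)\fh_c$, where $O$ is
again the zero section. Since $I_n$ is the orthogonal complement of
$E_{\rho_n}I$ in $I(\rho_n)$, it follows from \eqref{equation:persist} that
an invariant vector orthogonal to $I$ has a representative with
$h_n\in I_n$. Hence
\begin{equation}\label{equation:gap}
\|\Op(e^{-|\xi|^2})h\|\leq\tfrac12\|h\|
\quad\text{for all invariant }h\perp I,
\end{equation}
and equality holds for some $h\neq0$. The projection of this $h$ to $\fh_c$
is non-zero, invariant and orthogonal to $I$. From now on $h$ denotes this
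projection.

{\em The measure $\overline W_h$ is singular.} The vector $P(O)h$ is
invariant, orthogonal to $I$, and fixed by $\Op(e^{-|\xi|^2})$. By
\eqref{equation:gap} it is zero. Let $N$ be an invariant Borel set of
volume zero which carries the singular part of $\overline W_h$. The
restriction of $W_h$ over $M\setminus N$ is invariant, has absolutely
continuous projection, and gives no mass to $O$. Since $\rho$ preserves no
semidefinite metric, Lemma \ref{lemma:gauge} shows that it is zero. So
$\overline W_h$ is carried by $N$.

{\em Lowering the frequency.} Let $g=(|h_n|)$. It is invariant, because
$\pi_{\rho_n}(\g)$ commutes with taking absolute values. It lies in
$\fh_c$: approximate $h$ by vectors in $\fd$, and use
$|\nabla|w||\leq|\nabla w|$ and \eqref{equation:criterion}. Write
$W=W_g=\int W_x\,d\overline W$. By \eqref{equation:base},
$\overline W=\overline W_h$. This measure is singular, while
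$\overline W_z=|z|^2m$ for $z\in I$. So $P(B)g\perp I$ for every Borel set
$B$.

Let $\chi\geq0$ be smooth. Apply \eqref{equation:harnack} to
$w=\chi|h_n|$ and take the inner product with $w$. In the limit this gives
$$\int\chi^2e^{-|\xi|^2}\,dW\leq C\tau^d\int\chi^2e^{-\tau|\xi|^2}\,dW.$$
Hence $\int e^{-|\xi|^2}dW_x\leq C\tau^d\int e^{-\tau|\xi|^2}dW_x$ for
$\overline W$ almost every $x$ and all integers $\tau\geq1$. If
$0\notin\supp W_x$, the right side tends to zero as $\tau\to\infty$, which
is impossible. So $0\in\supp W_x$ almost everywhere.

Take $q$ and $\beta$ from Lemma \ref{lemma:gauge} for $W$. For $\delta>0$,
let $Y\subset M$ be the set where the conditional $\overline W$ probability
of $\{\beta\geq\delta\}$, given the invariant $\sigma$-algebra, is at least
$1/2$. The set $Y$ is invariant, and we fix $\delta$ so small that
$\overline W(Y)>0$. Put
$$B=\{(x,\xi):x\in Y,\ q(x,\xi)\leq\delta/2\}.$$
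The function $x\mapsto W_x(\{q\leq\delta/2\})$ is invariant. It is positive
almost everywhere, because $0\in\supp W_x$ and $q\leq|\xi|/\beta$. It
follows that $W(B)>0$, and that at least half of the mass of $B$ lies over
$\{\beta\geq\delta\}$. On that part $|\xi|\leq q/\beta\leq1/2$. Therefore
$$\|\Op(e^{-|\xi|^2})P(B)g\|^2\geq\tfrac12e^{-1/2}\,W(B)
>\tfrac14\|P(B)g\|^2.$$
But $P(B)g$ is invariant and orthogonal to $I$. This contradicts
\eqref{equation:gap}. \qed

\appendix
\section{Sources of the method and the remaining case}

\subsection{Relations to other work}
Passing to an ultralimit of perturbed actions and applying property $(T)$
to the limit is the strategy of Fisher and Margulis \cite{FM1}. They work
with actions that are almost isometric on a Sobolev space. Here the action
may be far from isometric, and Lemma \ref{lemma:commutator}, a standard
real interpolation estimate between $H^1$ and $H^{-1}$, supplies the almost
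invariant vectors. The use of $\pi_\rho$ together with
\eqref{equation:persist} is due to \cite{Se} and \cite{KLZ}.

The measures $W_h$ are semiclassical measures in the sense of G\'erard
\cite{Ge} and of Lions and Paul \cite{LP}. Obtaining an invariant measure
on covectors from an invariant vector is familiar from proofs of property
$(T)$, for example \cite{Bu}. Microlocal methods on $T^*M$ are applied to
random diffeomorphisms, under a uniform hypothesis, in \cite{DD}. Lemma
\ref{lemma:gauge} is a form of the principle of Furstenberg and Zimmer that
an invariant probability measure on a vector bundle reduces the cocycle on
its span to a compact group; see \cite{Z1}. Proposition
\ref{proposition:continuation} is an uncertainty principle of the same kind
as the Logvinenko--Sereda theorem.

\subsection{The remaining case}
Ergodic actions with an invariant semidefinite metric do exist. If the
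metric is positive definite, Zimmer \cite{Z2} showed that the action has
discrete spectrum, and Lee and Miller \cite{LM} recently proved that a
smooth action of this kind is isometric. It is then locally rigid by
\cite{FM1}. Metrics of intermediate rank occur for actions by automorphisms
of Heisenberg nilmanifolds, where the square of the contact form is
invariant. In that situation the proof of Theorem \ref{theorem:dimension}
breaks down at one step: $W_h$ may be a non-zero measure lying over volume.
We do not know how to exclude this for a general group with property $(T)$.

\end{document}
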